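\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Md}{\mathrm{M}_d}
\newcommand{\hh}{\hat h}
\newcommand{\hcrit}{\hat h_{\mathrm{crit}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}

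\title[On the number of postcritically finite maps]{On the number of
postcritically finite rational maps with a field of moduli of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the postcritically finite rational maps of a fixed degree
$d\geq2$, other than Latt\`es maps, whose field of moduli has degree at
most $D$. We show that they form $O(D^{2d-1+\eps})$ conjugacy classes.
It follows that almost all of them have large Galois orbits; for instance
the $n$-th Gleason polynomial has at most $2^{n/2+o(n)}$ irreducible
factors. These results come from a counting theorem, with optimal
exponent, for parameters of small canonical height in families of
dynamical systems.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fix an integer $d\geq2$. The conjugacy classes of rational maps of degree
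$d$ on $\PP^1$ form an affine variety $\Md$ over $\Q$ of dimension $2d-2$
\cite{Sil98}. A map is postcritically finite, or PCF, if each of its
critical points has a finite orbit. By Thurston's rigidity theorem
\cite{DH93}, a PCF map $f$ that is not a Latt\`es map defines an algebraic
point of $\Md$. The residue field of this point is the field of moduli of
$f$, and we denote its degree over $\Q$ by $\delta(f)$.

Let $N_d(D)$ be the number of classes of non-Latt\`es PCF maps with
$\delta(f)\leq D$. Benedetto, Ingram, Jones and Levy \cite{BIJL14} proved
that these classes have bounded height. So $N_d(D)$ is finite, and
counting all the points of bounded height gives
$N_d(D)\leq\exp(O(D^2))$. Much more is expected. PCF maps play in $\Md$
the role of CM points in the moduli space of abelian varieties, and the
number of CM points of degree at most $D$ is polynomial in $D$, by
Siegel's theorem for elliptic curves and by \cite{Tsi18} in general. Those
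results rest on class field theory, and no such description of the Galois
action on PCF maps is available. As far as we know, no polynomial bound
for $N_d(D)$ was known for any $d$. We prove:

\begin{thmx}[Theorem \ref{pcf}]
\label{A}
For all $\eps>0$ we have $N_d(D)=O(D^{2d-1+\eps})$. More generally, a
subvariety of $\Md$ of dimension $N$ contains $O(D^{N+1+\eps})$
non-Latt\`es classes with $\delta(f)\leq D$ and critical height at most
$D^{-2-\eps}$.
\end{thmx}

For polynomials of degree $d$ the bound is $O(D^{d+\eps})$. In the other
direction $N_d(D)$ is at least a constant times $D$, so its growth is
indeed polynomial.

Theorem \ref{A} says that small Galois orbits are rare. The classical
test case is the Gleason polynomial $G_n$, whose roots are the $c$ such
that $0$ has exact period $n$ under $z^2+c$. Its degree is asymptotic to
$2^{n-1}$ and it is conjectured to be irreducible over $\Q$. Its
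factorization modulo $2$ shows that its factors have degree at least $n/2$
\cite{BFKP22}.

\begin{thmx}[Corollaries \ref{orbits} and \ref{gleason}]
\label{B}
Let $\alpha<1/(2d-1)$. In any set of $M$ non-Latt\`es PCF classes in
$\Md$, all but $o(M)$ satisfy $\delta(f)>M^\alpha$. The polynomial $G_n$
has $O(2^{(1/2+\eps)n})$ irreducible factors, and all but an exponentially
small proportion of its roots have degree greater than $2^{(1/2-\eps)n}$.
\end{thmx}

We do not obtain such a lower bound for every individual map.

The main fact about critical points that we use is Ingram's theorem
\cite{Ing18} that the critical height is comparable to a Weil height on
$\Md$. Consider more generally a family $(f_x)$ of endomorphisms of
$\PP^q$ with marked points $a_1(x),\dots,a_p(x)$, parametrized by an
affine variety $U$ of dimension $N$, and let $\hh(x)$ be the sum of the
canonical heights of the $a_l(x)$ for $f_x$.

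\begin{thmx}[Theorem \ref{main}]
\label{C}
Suppose that $\hh\geq c_1h-c_2$ on $U(\Qb)$ with $c_1>0$. Then there are
$O(D^{N+1+\eps})$ points $x\in U(\Qb)$ of degree at most $D$ with
$\hh(x)\leq D^{-2-\eps}$.
\end{thmx}

In this generality the exponent $N+1$ cannot be lowered (Example
\ref{torus}).

The closest earlier results concern a single dynamical system. Masser
\cite{Mas84} for abelian varieties and Baker \cite{Bak06} for a rational
map counted the small points that are defined over one field of degree
$D$. Yap \cite{Yap24} treats all fields of degree at most $D$ at once: for
a polarized endomorphism of a smooth projective variety, he shows that the
preperiodic points of degree at most $D$ lie on a hypersurface of degree
polynomial in $D$. In dimension one this bounds their number, and he also
derives that bound from the quantitative equidistribution theorem of Favre
and Rivera-Letelier \cite{FRL06}. The latter applies to the Mandelbrot
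set too, so the family $z^2+c$ could be treated by potential theory. What
is new here is the case of a non-compact parameter space of arbitrary
dimension.

We use interpolation determinants, in the manner of Bombieri and Pila
\cite{BP89}. As in the work of Baker and of Looper \cite{Loo24}, their
entries are products of coordinates of iterates. In a family these
products no longer span all polynomials, and we replace this property by a
zero estimate that holds on all subvarieties. As in \cite{Yap24}, we
exploit the fact that $D$ points cannot be evenly spread among many more
than $D$ regions. To get the exponent $N+1$ we let the size of the regions
depend on the Hilbert function of the Galois orbit. Our chains of
subvarieties follow the pattern of the zero estimates and interpolation
estimates of \cite{Phi86,CP99}.

\subsection*{Plan of the article}

Sections \ref{hilbert} to \ref{cells} prepare the proof. Section
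\ref{hilbert} deals with Hilbert functions. In Section \ref{forms} we
build polynomials from the marked orbits and prove the zero estimate. In
Section \ref{cells} we cut the parameter space into cells, and compare the
number of cells met by a Galois orbit with its Hilbert function.

Theorem \ref{C} is proved in Section \ref{count}. We deduce Theorems
\ref{A} and \ref{B} in Section \ref{appl}, and discuss the exponents in
Section \ref{examples}.

\subsection*{Notation}

We see $\Qb$ as a subfield of $\C$. We write $h$ for the absolute
logarithmic Weil height on projective space, and $h(x)=h([1:x])$ on
$\A^r$. The norm $\|\cdot\|$ is the Hermitian norm.

Varieties are reduced, and are defined over $\Q$ unless we say otherwise.
Irreducible means irreducible over the ground field. So an irreducible
variety of dimension $0$ is a $\Gal(\Qb/\Q)$-orbit, and from Section
\ref{cells} on the word orbit has this meaning. The degree of a closed
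subvariety of $\A^r$ is that of its closure in $\PP^r$.

\section{Some results on Hilbert functions}
\label{hilbert}

\subsection{Upper bounds}

For a closed subvariety $Y$ of $\A^r$, let $H_Y(n)$ be the dimension of
the space of restrictions to $Y$ of polynomials of degree at most $n$. If
$\dim Y>0$ then $H_Y(n)>n$.

\begin{lemm}
\label{upper}
Let $Y$ be irreducible of dimension $\nu$, and let $a,n\geq1$ be integers.
\begin{enumerate}
\item $H_Y(an)\leq a^rH_Y(n)$.
\item $H_Y(n)\leq\binom{n+\nu}{\nu}\deg Y$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose a monomial order that refines the degree. Then $H_Y(n)$ counts the
monomials of degree at most $n$ outside the initial ideal of $Y$. Dividing
all exponents by $a$ and rounding down maps the monomials counted by
$H_Y(an)$ to those counted by $H_Y(n)$, with fibers of size at most $a^r$.
This gives (1). Part (2) is the main theorem of \cite{Cha89}.
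\end{proof}

\subsection{A lower bound}

Let $U\subset\A^r$ be a closed subvariety, and let $u=(u_0,\dots,u_s)$ be
polynomials over $\Q$ with no common zero on $U$. For an irreducible curve
$\Gamma\subset U_\C$, let $\deg(u|\Gamma)$ be the degree of
$u^*\mathcal{O}(1)$ on the smooth projective model of $\Gamma$.

\begin{defi}
We say that $u$ exceeds degree $n$ if $\deg(u|\Gamma)>n\deg\Gamma$ for
every irreducible curve $\Gamma\subset U_\C$.
\end{defi}

\begin{prop}
\label{growth}
Suppose that $u$ exceeds degree $n\geq0$. Let $E$ be a vector space of
polynomials of degree at most $n$, and let $E(b)$ be spanned by the
products of an element of $E$ and a monomial of degree $b$ in the $u_i$.
Then for every irreducible closed $Y\subset U$ of dimension $\nu$,
$$\dim E(b)|_Y\geq\binom{b+\nu}{\nu}\dim E|_Y .$$
\end{prop}

\begin{proof}
We allow $Y$ and $E$ to be defined over any finitely generated field
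$K\subset\C$, and use induction on $\nu$ and $b$. The case $b=0$ is
trivial. If $\nu=0$, multiply by $u_i^b$ for some $u_i$ that is non-zero
on $Y$.

Let $\nu,b\geq1$. Take $t_0,\dots,t_s\in\C$ algebraically independent over
$K$, and put $K'=K(t_0,\dots,t_s)$ and $v=\sum t_iu_i$. Extending scalars
to $K'$ keeps $Y$ irreducible and does not change dimensions. Let $Y'$ be
the zero locus of $v$ in $Y_{K'}$. The variety
$\{(y,\xi)\in Y\times\A^{s+1},\ \sum\xi_iu_i(y)=0\}$ is a vector bundle
over $Y$, and $Y'$ is its generic fiber over $\A^{s+1}$. So $Y'$ is empty
or irreducible of dimension $\nu-1$.

Cut $Y_\C$ by an affine subspace of codimension $\nu-1$ whose coefficients
are algebraically independent over $K'$. We get a curve of degree
$\deg Y$, with components $\Gamma_i$, which meets $Y'$ in $\deg Y'$
points. The $t_i$ are generic over the field of definition of this curve,
so $v$ has exactly $\sum\deg(u|\Gamma_i)$ zeros on it. Hence
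$\deg Y'>n\deg Y$. By B\'ezout's theorem, an element of $E\otimes K'$ that
vanishes on $Y'$ vanishes on $Y$, so $\dim E|_{Y'}=\dim E|_Y$.

The kernel of the surjection $E(b)|_Y\to E(b)|_{Y'}$ contains
$vE(b-1)|_Y$. Therefore
$\dim E(b)|_Y\geq\dim E(b-1)|_Y+\dim E(b)|_{Y'}$, and Pascal's rule
concludes the induction.
\end{proof}

\section{Forms along the marked orbits}
\label{forms}

\subsection{Marked families}

\begin{defi}
\label{family}
A marked family of degree $d\geq2$ consists of:
\begin{enumerate}
\item an irreducible closed subvariety $U\subset\A^r$, of dimension $N$;
\item homogeneous polynomials $F_0,\dots,F_q$ of degree $d$ in $q+1$
variables, with coefficients in $\Q[X]=\Q[X_1,\dots,X_r]$, which define an
endomorphism $f_x$ of $\PP^q$ for every $x\in U(\C)$;
\item vectors $a_1,\dots,a_p\in\Q[X]^{q+1}$, none of which vanishes at a
point of $U(\C)$.
\end{enumerate}
For $x\in U(\Qb)$ we put $\hh(x)=\sum_l\hh_{f_x}(a_l(x))$, where
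$\hh_{f_x}$ is the canonical height. We say that the family satisfies the
height inequality if there are $c_1,c_2>0$ with $\hh(x)\geq c_1h(x)-c_2$
for all $x\in U(\Qb)$.
\end{defi}

Any algebraic family of endomorphisms with marked points over a number
field is a finite union of such families: regard the base as a variety
over $\Q$ and stratify it.

Until the end of Section \ref{count} we fix a marked family that satisfies
the height inequality. The constants $c_i$ and those implied by $O(\cdot)$
depend only on this family. Let $a_{l,j}\in\Q[X]^{q+1}$ be the image of
$a_l$ by the $j$-th iterate of $(F_0,\dots,F_q)$, and let
$u_j=a_{1,j}\otimes\dots\otimes a_{p,j}$.

\begin{lemm}
\label{basic}
\begin{enumerate}
\item There is $c_0\geq1$ such that $\deg a_{l,j}\leq c_0d^j$.
\item $h(a_{l,j}(x))=d^j\hh_{f_x}(a_l(x))+O(1+h(x))$ for $x\in U(\Qb)$.
\item For $j$ large enough, $u_j$ exceeds degree $c_1d^j/2$.
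\end{enumerate}
\end{lemm}

\begin{proof}
We have $\deg a_{l,j+1}\leq d\deg a_{l,j}+O(1)$, which gives (1). Part (2)
follows from the estimate $\hh_{f_x}=h+O(1+h(x))$ of
\cite[Theorem 3.1]{CS93}.

By (2) and the height inequality,
$h(u_j(x))\geq(c_1d^j-O(1))h(x)-O(d^j)$. On an irreducible curve $\Gamma$
over $\Qb$, the ratio $h(u_j(x))/h(x)$ tends to
$\deg(u_j|\Gamma)/\deg\Gamma$ as $h(x)\to\infty$
\cite[\S B.3]{HS00}. This proves (3) for such curves. A curve over $\C$ is
the geometric generic fiber of a family over $\Qb$, up to extension of
scalars, and a general closed fiber has the same two degrees.
\end{proof}

\subsection{Forms and the product formula}
\label{conventions}

Fix $0<\eps\leq1$ and a number $0<\eta<1$, which will be chosen small in
terms of $\eps$ and the family. From now on $D$ is an integer that is
large in terms of all these data. We write $A\lle B$, or $B\gge A$, if
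$$A\leq\exp(C\sqrt{\log D})\,B$$
for a constant $C$ that depends only on the family, $\eps$ and $\eta$. Such
a factor is smaller than any fixed positive power of $D$.

Let $Z(D)$ be the set of $x\in U(\Qb)$ with $[\Q(x):\Q]\leq D$ and
$\hh(x)\leq D^{-2-\eps}$. It is stable under $\Gal(\Qb/\Q)$. By the height
inequality and Lemma \ref{basic},
\begin{equation}
\label{bounded}
h(x)=O(1)\quad\text{and}\quad h(a_{l,j}(x))=O(1)
\qquad\text{for }x\in Z(D),\ d^j\leq D^{2+\eps}.
\end{equation}

Put $a_*=(1,X_1,\dots,X_r)$. We let $\iota$ run over the symbol $*$ and
the pairs $(l,j)$ with $1\leq l\leq p$, $j\geq0$ and $d^j\leq D^{2+\eps}$.

\begin{defi}
A type is a family $\theta=(\theta_\iota)$ of non-negative integers. We
put $|\theta|=\sum\theta_\iota$ and
$\deg\theta=\theta_*+\sum\theta_{l,j}d^j$. A form of type $\theta$ is a
complex polynomial $P$ in one group of variables for each vector
$a_\iota$, homogeneous of degree $\theta_\iota$ in this group. Its value
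at $x\in U(\C)$ is
$$P[x]=P\big((a_\iota(x))_\iota\big)\prod_\iota\|a_\iota(x)\|^{-\theta_\iota}.$$
For a closed subvariety $Y\subset U$, we denote by $\cF_Y(\theta)$ the
space of functions $x\mapsto P[x]$ on $Y(\C)$, for $P$ of type $\theta$.
\end{defi}

A monomial satisfies $|P[x]|\leq1$. Substituting the $a_\iota$ in a form
of type $\theta$ gives a polynomial in $X$ of degree at most
$c_0\deg\theta$ with the same zeros. So by Lemma \ref{upper}, for $Y$
irreducible,
\begin{equation}
\label{dimF}
\dim\cF_Y(\theta)\lle H_Y(n)\qquad\text{if }\deg\theta\lle n .
\end{equation}
The next lemma involves $|\theta|$, which can be much smaller than
$\deg\theta$.

\begin{lemm}
\label{liouville}
Let $P_1,\dots,P_w$ be forms of type $\theta$ with integer coefficients,
and let $x_1,\dots,x_w\in Z(D)$ satisfy $\det(P_i[x_s])\neq0$. Let $L/\Q$
be a finite Galois extension over which the $x_s$ are defined. Then the
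mean of $\log|\det(P_i[\sigma x_s])|$ over $\sigma\in\Gal(L/\Q)$ is at
least $-O(w|\theta|)$.
\end{lemm}

\begin{proof}
The number $\det\big(P_i((a_\iota(x_s))_\iota)\big)$ lies in $L^\times$.
At a finite place $v$ its absolute value is at most
$\prod_{s,\iota}\|a_\iota(x_s)\|_v^{\theta_\iota}$, where $\|\cdot\|_v$ is
the maximum norm. By the product formula, the mean in the statement is at
least $-\sum_{s,\iota}\theta_\iota(h(a_\iota(x_s))+O(1))$. We conclude by
\eqref{bounded}.
\end{proof}

\subsection{The zero estimate}

Put $\ell=\lfloor\sqrt{\log D}\rfloor$, $\lambda=d^\ell$ and
$b=\lfloor c_1\lambda/(5pc_0)\rfloor$. Let $\beta_i$ be the type equal to
$b$ at the indices $(l,\ell),(l,2\ell),\dots,(l,i\ell)$ for all $l$, and
to $0$ elsewhere. For an integer $1\leq n\leq D^{2+\eps}$ we put
$\beta(n)=\beta_i$, where $\lambda^i\leq n<\lambda^{i+1}$. Here
$i=O(\sqrt{\log D})$, so that
$$|\beta(n)|\lle1,\qquad\deg\beta(n)\lle n .$$

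\begin{prop}
\label{zero}
Let $Y\subset U$ be closed and irreducible of dimension $\nu\geq0$, and
let $1\leq n\leq n'\leq D^{2+\eps}$ be integers. Then
\begin{enumerate}
\item $\dim\cF_Y(\beta(n))\gge H_Y(n)$;
\item $H_Y(n')\gge(n'/n)^\nu H_Y(n)$.
\end{enumerate}
\end{prop}

The constants do not depend on $Y$, whose degree can be arbitrarily large.

\begin{proof}
Write $w_Y(i)=\dim\cF_Y(\beta_i)$. Forms of type $\beta_{i-1}$ give
polynomials of degree at most $2pbc_0\lambda^{i-1}<c_1\lambda^i/2$. The
monomials of type $\beta_i-\beta_{i-1}$ give the monomials of degree $b$
in $u_{i\ell}$. So Lemma \ref{basic} and Proposition \ref{growth} give,
for some $0<c<1$ depending only on the family,
\begin{equation}
\label{step}
w_Y(i)\geq c\lambda^{\dim Y}w_Y(i-1).
\end{equation}

We construct irreducible varieties $U=Y_0\supset Y_1\supset\cdots$
containing $Y$, of dimensions $\nu_i$. To get $Y_i$, start from $Y_{i-1}$.
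As long as some form of type $\beta_i$ over $\Q$ vanishes on $Y$ but not
on the current variety, replace this variety by a component, containing
$Y$, of its intersection with the zero locus of the form. At the end
$w_{Y_i}(i)=w_Y(i)$, and by B\'ezout's theorem
$$\deg Y_i\leq(c_1\lambda^{i+1})^{\nu_{i-1}-\nu_i}\deg Y_{i-1}.$$
Since
$\sum_{s=1}^is(\nu_{s-1}-\nu_s)=\nu_0+\dots+\nu_{i-1}-i\nu_i$, Lemma
\ref{upper} gives
$$H_Y(\lambda^i)\leq H_{Y_i}(\lambda^i)=O(\lambda^{i\nu_i}\deg Y_i)
=O(\lambda^{2N+\nu_1+\dots+\nu_i}).$$
On the other hand, \eqref{step} applied to $Y_i$ gives
$w_Y(i)\geq c\lambda^{\nu_i}w_{Y_i}(i-1)\geq c\lambda^{\nu_i}w_Y(i-1)$,
and so $w_Y(i)\geq c^i\lambda^{\nu_1+\dots+\nu_i}$. As $\lambda\lle1$ and
$c^{-i}\lle1$, we get $w_Y(i)\gge H_Y(\lambda^i)$. With Lemma \ref{upper}
this proves (1).

Iterating \eqref{step} gives
$\dim\cF_Y(\beta(n'))\gge(n'/n)^\nu\dim\cF_Y(\beta(n))$. Now (2) follows
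from (1) and \eqref{dimF}.
\end{proof}

\section{Cells in the parameter space}
\label{cells}

\subsection{Definition of the cells}

Put
$$g=\lfloor\eta\log_dD\rfloor,\qquad\Delta=d^g,\qquad\tau=D^{\eta^2},$$
so that $D^\eta/d\leq\Delta\leq D^\eta$. Recall that the exponent in
$\Delta^{O(1)}$ does not depend on $\eta$.

By \eqref{bounded}, the mean of $\log\|a_*(x)\|$ over an orbit in $Z(D)$
is $O(1)$. So there is a compact set $\Omega\subset U(\C)$, depending only
on the family, that contains at least $9/10$ of every such orbit. Let
$\Omega'$ be a compact neighborhood of $\Omega$ in $\C^r$ on which the
resultant of the $F_i$ does not vanish. We give projective spaces the
Fubini--Study distance
$\arccos(|\langle y,z\rangle|/\|y\|\|z\|)$. The map
$(x,y)\mapsto(x,f_x(y))$ is holomorphic near $\Omega'\times\PP^q(\C)$, and
Lipschitz on this set with some constant $\Lambda\geq1$. We put
$$\rho=\Lambda^{-g}\Delta^{-2},\qquad\text{so that }\rho^{-1}\leq\Delta^{O(1)}.$$

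Partition $\PP^r(\C)$ and $\PP^q(\C)$ into pieces of diameter at most
$2\rho$, by assigning each point to a nearest point of a maximal
$\rho$-separated set. By a volume count, each piece is within distance
$\rho$ of $O(1)$ others. So we can color the pieces with $O(1)$ colors in
such a way that distinct pieces of the same color are at distance at least
$\rho$.

\begin{defi}
Let $k\geq0$ be an integer with $\Delta^k\leq D^2$. The indices of level
$k$ are $*$ and the $(l,ig)$ with $0\leq i\leq k$. Two points
$x,y\in\Omega$ are in the same cell of level $k$ if $a_\iota(x)$ and
$a_\iota(y)$ are in the same piece for each index $\iota$ of level $k$.
The color of a cell is the list of the colors of these pieces. We denote
by $\gamma_k$ the type equal to $1$ at the indices of level $k$ and to $0$
elsewhere.
\end{defi}

We have $k\leq3/\eta$. So the number of colors of cells and $|\gamma_k|$
are bounded independently of $D$. Moreover $\deg\gamma_k=O(\Delta^k)$, and
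there are at most $D^{O(1)}$ cells of level $k$.

\subsection{Peak forms}

For $x\in U(\C)$ and a type $\theta$, let $G_{x,\theta}$ be the form of
type $\theta$ with values
$$G_{x,\theta}[y]=\prod_\iota\left(
\frac{\langle a_\iota(y),a_\iota(x)\rangle}{\|a_\iota(y)\|\,\|a_\iota(x)\|}
\right)^{\theta_\iota}.$$
It is bounded by $1$, and equal to $1$ at $x$. Suppose that
$\theta\geq M\gamma_k$, and that $x$ and $y$ lie in distinct cells of
level $k$ of the same color. Then
\begin{equation}
\label{peak}
|G_{x,\theta}[y]|\leq(\cos\rho)^M\leq e^{-M\rho^2/2}.
\end{equation}

\begin{lemm}
\label{fewcells}
There is a constant $c_3\geq1$ such that every irreducible closed
$Y\subset U$ meets at most $\Delta^{c_3}H_Y(\Delta^k)$ cells of level $k$.
\end{lemm}

\begin{proof}
Fix a color, and choose a point of $Y(\C)$ in each cell of this color that
meets $Y$. Let $M=\lceil\Delta/\rho^2\rceil$. By \eqref{peak} the matrix
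$(G_{x,M\gamma_k}[y])$ indexed by these points is strictly diagonally
dominant. So their number is at most $\dim\cF_Y(M\gamma_k)$, which is at
most $\Delta^{O(1)}H_Y(\Delta^k)$ by Lemma \ref{upper}. It remains to sum
over the colors.
\end{proof}

\subsection{Forms that are small on given cells}

\begin{lemm}
\label{small}
After increasing $c_3$, the following holds. Let $Y\subset U$ be closed
and irreducible, and let $\cC$ be a non-empty set of cells of level $k$
with $\Delta^{c_3}|\cC|\leq H_Y(\Delta^k)$. Then there is a form $S$ of
type $\beta(\Delta^k)$ with integer coefficients, not identically zero on
$Y$, such that $|S[x]|\leq D^{O(1)}$ on $U(\C)$ and $|S[x]|\leq e^{-\tau}$
on every cell of $\cC$.
\end{lemm}

\begin{proof}
Write $\beta=\beta(\Delta^k)$. Let $P_1,\dots,P_w$ be monomials that give
a basis of $\cF_Y(\beta)$. Then $H_Y(\Delta^k)\lle w\leq D^{O(1)}$ by
Proposition \ref{zero} and \eqref{dimF}.

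Let $B$ be a cell and $x_0\in B$. For each $(l,j)$ with $j\leq kg$, choose
a coordinate of $a_{l,j}(x_0)$ of largest modulus, and let $y_{l,j}(x)$ be
$a_{l,j}(x)$ divided by the corresponding coordinate. Let $z(x)$ be the
point formed by $x$ and the $y_{l,ig}(x)$ for $0\leq i\leq k$. It lies in
an affine space of dimension $N'=r+pq(k+1)=O(1/\eta)$. Let $\Pi$ be the
polydisk of radius $\rho\Delta$ around $z(x_0)$. For $x\in B$ we have
$z(x)=z(x_0)+O(\rho)$, so $z(x)$ is in the polydisk three times smaller.

Write $j=ig+i'$ with $0\leq i'<g$. Then $y_{l,j}$ is obtained from
$(x,y_{l,ig})$ by applying $f_x^{i'}$. On $\Pi$ the result stays within
distance $O(\Lambda^g\rho\Delta)=O(1/\Delta)$ of its value at the center.
So the coordinates of $y_{l,j}$ are given by holomorphic functions on
$\Pi$ that are bounded by $2$. Hence there are holomorphic functions
$\phi_i$ on $\Pi$, bounded by $2^{|\beta|}$, such that
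$$P_i[x]=\omega(x)\phi_i(z(x))\quad\text{for }x\in B,$$
where $|\omega|\leq1$ and $\omega$ does not depend on $i$.

Rescale $\Pi$ to the unit polydisk. A combination of the $\phi_i$ with
coefficients in $\{-1,0,1\}$ is bounded by $w2^{|\beta|}\leq e^\tau$. By
Cauchy's inequalities, so are its Taylor coefficients and its homogeneous
components. So the terms of degree greater than $3\tau$ contribute at most
$2e^{-2\tau}$ at the points $z(x)$, $x\in B$. The number of remaining
coefficients is at most $(3\tau+1)^{N'}\leq\Delta^{O(1)}$.

Cover the disk of radius $e^\tau$ by $e^{7\tau}$ sets of diameter
$e^{-2\tau}$. Sort the $2^w$ combinations with coefficients in $\{0,1\}$
according to the sets in which these Taylor coefficients fall, for all
$B\in\cC$. There are at most $\exp(\Delta^{O(1)}|\cC|)$ classes, which is
less than $2^w$ if $c_3$ is large enough. Let $S$ be the difference of two
combinations of the $P_i$ in the same class. It is non-zero on $Y$, it is
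bounded by $w$, and on the cells of $\cC$ it is bounded by
$(\Delta^{O(1)}+2)e^{-2\tau}\leq e^{-\tau}$.
\end{proof}

This gives a converse to Lemma \ref{fewcells} for orbits of small height.

\begin{coro}
\label{spread}
Let $\mathcal{O}\subset Z(D)$ be an orbit, and let $\cC$ be a set of cells
of level $k$ that covers at least half of $\mathcal{O}$. Then
$|\cC|>\Delta^{-c_3}H_{\mathcal{O}}(\Delta^k)$.
\end{coro}

\begin{proof}
Otherwise apply Lemma \ref{small} to $Y=\mathcal{O}$. The form $S$
vanishes nowhere on $\mathcal{O}$, and the mean of $\log|S[x]|$ over
$\mathcal{O}$ is at most $-\tau/2+O(\log D)$. As
$|\beta(\Delta^k)|\lle1$, this contradicts Lemma \ref{liouville} with
$w=1$.
\end{proof}

\section{Counting parameters of small height}
\label{count}

\subsection{Statement}

\begin{theo}
\label{main}
Consider a marked family of dimension $N$ that satisfies the height
inequality, and let $\eps>0$. There is a constant $C$ such that for all
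$D\geq1$,
$$\#\{x\in U(\Qb),\ [\Q(x):\Q]\leq D,\ \hh(x)\leq D^{-2-\eps}\}\leq CD^{N+1+\eps}.$$
\end{theo}

These sets are finite by \eqref{bounded} and Northcott's theorem. So we
can assume that $\eps\leq1$ and that $D$ is large. It is then enough to
prove the bound for every Galois-stable subset $Z\subset Z(D)$ with
$|Z|\leq D^{N+3}$: if $Z(D)$ were larger than this, it would contain such
a subset with at least $D^{N+3}-D$ elements. We fix such a $Z$.

\subsection{A hypersurface through the orbits of a given level}

\begin{defi}
Let $Y\subset U$ be closed and irreducible of positive dimension, and let
$\mathcal{O}\subset Z\cap Y(\C)$ be an orbit. The level of $\mathcal{O}$
in $Y$ is the smallest $k\geq0$ such that
$H_{\mathcal{O}}(\Delta^k)\leq\Delta^{-2c_3}H_Y(\Delta^k)$.
\end{defi}

As $H_{\mathcal{O}}\leq D$ and $H_Y(n)>n$, the level exists and satisfies
$\Delta^k\leq D\Delta^{2c_3+1}$. For $\eta$ small this is at most $D^2$.
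As $H_Y(1)\leq r+1$, we have $k\geq1$. By minimality of $k$ and Lemma
\ref{upper},
\begin{equation}
\label{level}
\Delta^{-2c_3-r}H_Y(\Delta^k)\leq H_{\mathcal{O}}(\Delta^k)
\leq\Delta^{-2c_3}H_Y(\Delta^k).
\end{equation}

\begin{prop}
\label{cut}
For every such $Y$ and every $k$, there is a polynomial in $\Q[X]$ of
degree at most $D\Delta^{k+O(1)}$ that vanishes on all the orbits of level
$k$ in $Y$, but not on $Y$.
\end{prop}

\begin{proof}
We can assume that there is an orbit of level $k$. In this proof all cells
have level $k$, and $Z_Y=Z\cap Y(\C)$. Put
$$t=D\Delta,\qquad M=\lceil4t/\rho^2\rceil,\qquad m=M\Delta^k.$$
Then $m\leq D\Delta^{k+O(1)}\leq D^2\Delta^{O(1)}$, which is at most
$D^{2+\eps}$ for $\eta$ small. We can assume that
\begin{equation}
\label{dense}
\text{every polynomial of degree at most $m\Delta$ that vanishes on $Z_Y$
vanishes on $Y$.}
\end{equation}
Indeed $Z_Y$ is Galois-stable, so if this fails then it fails for a
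polynomial over $\Q$, and this polynomial is as required.

\medskip
\noindent{\bf Step 1:} We attach a finite set $T_B$ to each cell $B$.

Let $P_1,\dots,P_w$ be monomials that give a basis of $\cF_Y(\beta(m))$,
so that $H_Y(m)\lle w\leq D^{O(1)}$. For $x\in Y(\C)$ put
$v(x)=(P_i[x])_i\in\C^w$. We have $\|v(x)\|\leq\sqrt w$. Choose a subset
$T_B\subset B\cap Z_Y$, possibly empty, that maximizes
$$e^{t|T_B|}\Big\|\bigwedge_{x\in T_B}v(x)\Big\|.$$
Comparing with the subsets that have one element more or one element less,
we see that:
\begin{enumerate}
\item[(a)] for $y\in B\cap Z_Y$, the vector $v(y)$ is within distance
$e^{-t}$ of the span of $v(T_B)$;
\item[(b)] for $x\in T_B$, the vector $v(x)$ is at distance at least
$e^{-t}$ from the span of $v(T_B\setminus\{x\})$.
\end{enumerate}
By (b), for $x\in T_B$ there is a form $L_x$ of type $\beta(m)$ that is
equal to $1$ at $x$, vanishes on $T_B\setminus\{x\}$, and is bounded by
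$e^t\sqrt w$ on $Y(\C)$.

We say that an orbit $\mathcal{O}\subset Z_Y$ is heavy in $B$ if
$$\frac{|\mathcal{O}\cap B|}{|\mathcal{O}|}>\frac{2|T_B|}{w}.$$

\medskip
\noindent{\bf Step 2:} For each cell $B$, there is a polynomial
$Q_B\in\Q[X]$ of degree at most $m\Delta$ that vanishes on the orbits that
are heavy in $B$, but not on $Y$.

If not, the $P_i$ are linearly independent on the union of these orbits,
over $\Q$ and hence over $\C$. So there are points $x_1,\dots,x_w$ in this
union with $\det(P_i[x_s])\neq0$. For a Galois automorphism $\sigma$, let
$n_\sigma$ be the number of $s$ with $\sigma x_s\in B$. Using (a), write
each of the corresponding rows $v(\sigma x_s)$ as a vector in the span of
$v(T_B)$ plus a vector of norm at most $e^{-t}$. Expanding the determinant
and using Hadamard's inequality, we get
$$|\det(P_i[\sigma x_s])|\leq(2\sqrt w)^we^{-t(n_\sigma-|T_B|)}.$$
If $\mathcal{O}$ is heavy in $B$ then
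$$\frac{|\mathcal{O}\cap B|}{|\mathcal{O}|}-\frac{|T_B|}{w}
>\frac{|\mathcal{O}\cap B|}{2|\mathcal{O}|}\geq\frac1{2D}.$$
So the mean of $n_\sigma-|T_B|$ is at least $w/(2D)$. Lemma
\ref{liouville} now gives
$\Delta/2=t/(2D)\leq O(|\beta(m)|)+\log(2\sqrt w)\lle1$, which is false.

\medskip
\noindent{\bf Step 3:} Let $\cC$ be a non-empty set of cells with
$\Delta^{c_3}|\cC|\leq H_Y(\Delta^k)$. We show that
\begin{equation}
\label{light}
\sum_{B\in\cC}|T_B|\leq w/10 .
\end{equation}
Let $T$ be the union of the $T_B$ over the cells of $\cC$ of one color. As
the number of colors is bounded, it is enough to show that
$|T|\lle w/\sqrt\tau$.

Let $S$ be the form given by Lemma \ref{small}, and put
$\mu=\lceil M/\sqrt\tau\rceil$. For $0\leq i\leq\lceil\sqrt\tau\rceil$,
consider the type
$$\theta^{(i)}=\beta(m)+M\gamma_k+i\mu\,\beta(\Delta^k).$$
We have $|\theta^{(i)}|\lle M$ and $\deg\theta^{(i)}\lle m$. By
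\eqref{dimF}, the spaces $V_i=\cF_Y(\theta^{(i)})$ satisfy
$\dim V_i\lle w$. Multiplication by $S^\mu$ embeds $V_{i-1}$ in $V_i$,
because $Y$ is irreducible and $S$ is defined over $\Q$. So we can fix
$i\geq1$ with
$$\dim V_i-\dim V_{i-1}\lle w/\sqrt\tau .$$
We construct two subspaces of $V_i$ that meet trivially.

The first one, $E$, is spanned by the functions
$L_xG_{x,\theta^{(i)}}$ for $x\in T$. Such a function is equal to $1$ at
$x$ and to $0$ at the other points of $T$ in the same cell. By
\eqref{peak}, it is at most $e^{-t}\sqrt w$ in modulus at the remaining
points of $T$. As $|T|\sqrt w\leq D^{O(1)}$, a combination $\phi$ whose
largest coefficient has modulus $1$ satisfies $\max_T|\phi|\geq1/2$ and
$\sup_Y|\phi|\leq e^{2t}/2$. Hence $\dim E=|T|$ and
\begin{equation}
\label{big}
\max_T|\phi|\geq e^{-2t}\sup_Y|\phi|\qquad\text{for }\phi\in E.
\end{equation}

For the second one, let $R_1,\dots,R_{w'}$ be monomials that give a basis
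of $V_{i-1}$. By \eqref{dense}, the forms $S^\mu R_j$ are linearly
independent on $Z_Y$. By Lemma \ref{liouville} there are therefore points
$x_1,\dots,x_{w'}\in Z_Y$ such that the matrix $A=((S^\mu R_j)[x_s])$
satisfies $\log|\det A|\geq-O(w'|\theta^{(i)}|)$. All the singular values
of $A$ are at most $w'D^{O(\mu)}$, and $|\det A|$ is their product. So the
number of singular values smaller than $e^{-\tau\mu/2}$ is
$$\lle\frac{w'M}{\tau\mu}\lle\frac{w}{\sqrt\tau}.$$
The other singular values give a subspace $E'\subset S^\mu V_{i-1}$, of
codimension $\lle w/\sqrt\tau$ in $V_i$, whose elements
$\phi=\sum\xi_jS^\mu R_j$ satisfy
$\sup_Y|\phi|\geq e^{-\tau\mu/2}\|\xi\|/\sqrt{w'}$. On $T$ we have
$|S|\leq e^{-\tau}$, so $\max_T|\phi|\leq e^{-\tau\mu}\sqrt{w'}\|\xi\|$.
Thus
$$\max_T|\phi|\leq w'e^{-\tau\mu/2}\sup_Y|\phi|\qquad\text{for }\phi\in E'.$$
Since $\tau\mu\geq4t\sqrt\tau$, comparison with \eqref{big} shows that
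$E\cap E'=0$. So $|T|=\dim E\lle w/\sqrt\tau$, which proves
\eqref{light}.

\medskip
\noindent{\bf Step 4:} We cover the orbits of level $k$ by few of the
hypersurfaces $Q_B=0$.

Let $\mathcal{O}$ have level $k$, and let $\cC$ be the set of cells that
meet it. By Lemma \ref{fewcells} for $\mathcal{O}$ and \eqref{level}, Step
3 applies to $\cC$. So the cells in which $\mathcal{O}$ is not heavy
contain at most $1/5$ of $\mathcal{O}$. As $\Omega$ contains $9/10$ of
$\mathcal{O}$, the cells in which it is heavy cover more than half of it.
By Corollary \ref{spread} and \eqref{level}, their number is at least
$\Delta^{-3c_3-r}H_Y(\Delta^k)$. By Lemma \ref{fewcells} for $Y$, this is
a proportion at least $\kappa=\Delta^{-4c_3-r}$ of the cells that meet
$Y$.

It follows that for any set of orbits of level $k$, there is a cell in
which a proportion at least $\kappa$ of them are heavy. Remove these
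orbits and repeat. After at most
$1+\kappa^{-1}\log|Z|\leq\Delta^{O(1)}$ steps no orbit is left. The
product of the corresponding $Q_B$ has degree at most $m\Delta^{O(1)}$,
and it is non-zero on $Y$ because $Y$ is irreducible.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For each $Y$ and $k$, fix a polynomial $Q_{Y,k}$ as in Proposition
\ref{cut}. We attach to each orbit $\mathcal{O}\subset Z$ a chain of
irreducible varieties
$$U=Y_N\supset Y_{N-1}\supset\dots\supset Y_0=\mathcal{O},\qquad\dim Y_i=i,$$
and integers $k_N,\dots,k_1$. Given $Y_i$ with $i\geq1$, we let $k_i$ be
the level of $\mathcal{O}$ in $Y_i$, and $Y_{i-1}$ be a component of
$Y_i\cap\{Q_{Y_i,k_i}=0\}$ that contains $\mathcal{O}$.

\begin{lemm}
\label{product}
We have $\Delta^{k_1+\dots+k_N}\leq D\Delta^{O(1)}$.
\end{lemm}

\begin{proof}
Put $m_i=\max(k_i,\dots,k_N)$ and $m_{N+1}=0$. We claim that
$$H_{\mathcal{O}}(\Delta^{m_i})\geq
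\Delta^{i(m_i-m_{i+1})-O(1)}H_{\mathcal{O}}(\Delta^{m_{i+1}}).$$
This is clear if $m_i=m_{i+1}$. Otherwise $m_i=k_i$, and by \eqref{level}
and Proposition \ref{zero},
$$H_{\mathcal{O}}(\Delta^{m_i})\geq\Delta^{-O(1)}H_{Y_i}(\Delta^{m_i})
\geq\Delta^{i(m_i-m_{i+1})-O(1)}H_{Y_i}(\Delta^{m_{i+1}}).$$
The claim follows as $\mathcal{O}\subset Y_i$. We now multiply these
inequalities, and use $1\leq H_{\mathcal{O}}\leq D$ and
$\sum i(m_i-m_{i+1})=\sum m_i\geq\sum k_i$.
\end{proof}

Fix a sequence $(k_N,\dots,k_1)$ that occurs, and consider the orbits to
which it is attached. By B\'ezout's theorem, the total degree of their
varieties $Y_{i-1}$ is at most $D\Delta^{k_i+O(1)}$ times the total degree
of their varieties $Y_i$. So by Lemma \ref{product}, these orbits contain
at most
$$\deg U\prod_{i=1}^ND\Delta^{k_i+O(1)}\leq D^{N+1}\Delta^{O(1)}$$
points. There are at most $(3/\eta)^N$ sequences, so
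$|Z|\leq D^{N+1+O(\eta)}$. The implied constant depends only on the
family. Taking $\eta$ small enough proves the theorem.
\qed

\section{Application to postcritically finite maps}
\label{appl}

\subsection{The critical height}

From now on implied constants may depend on $\eps$. For a rational map $f$
of degree $d$ over $\Qb$, the critical height $\hcrit(f)$ is the sum of
the canonical heights of its $2d-2$ critical points, counted with
multiplicity. It depends only on the class of $f$, and it vanishes when
$f$ is PCF. Fix an ample Weil height $h_{\mathrm M}$ on a projective
closure of $\Md$.

The classes of Latt\`es maps of degree $d$ form a Galois-stable
constructible subset $\mathcal{L}$ of $\Md$, made of finitely many curves
and points \cite{Mil06}.

\begin{theo}[Ingram \cite{Ing18}]
\label{ingram}
There are $C_1,C_2>0$ such that $\hcrit\geq C_1h_{\mathrm M}-C_2$ on
$\Md(\Qb)\setminus\mathcal{L}$.
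\end{theo}

\subsection{Results}

\begin{theo}
\label{pcf}
Let $X$ be a subvariety of $\Md$ over $\Qb$, of dimension $N$, and let
$\eps>0$. The number of classes $f\in X(\Qb)\setminus\mathcal{L}$ with
$\delta(f)\leq D$ and $\hcrit(f)\leq D^{-2-\eps}$ is $O(D^{N+1+\eps})$,
where the constant depends on $X$ and $\eps$.
\end{theo}

\begin{proof}
Replace $X$ by the union of its conjugates, remove $\mathcal{L}$, and
stratify. By noetherian induction it is enough to treat some dense open
subset $X'$ of an irreducible locally closed subvariety of $\Md$, of
dimension at most $N$ and disjoint from $\mathcal{L}$.

Let $\mathcal{R}$ be the variety of tuples $(f,a_1,\dots,a_{2d-2})$, where
$f$ is a rational map of degree $d$ and $\sum[a_l]$ is its ramification
divisor. The map $\pi:\mathcal{R}\to\Md$ is surjective. Choose a closed
point of the fiber over the generic point of $X'$, and take its closure.
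After shrinking $X'$ to a suitable affine open subset, we obtain an
irreducible affine variety $U\subset\mathcal{R}$ such that $\pi:U\to X'$
is finite and surjective, and such that $f$ and the $a_l$ have homogeneous
coordinates that are regular functions on $U$. A closed embedding
$U\subset\A^r$ makes this a marked family with $q=1$, and
$\hh(x)=\hcrit(\pi(x))$.

The coordinates on $U$ are integral over the ring of functions of $X'$, so
$h(x)=O(1+|h_{\mathrm M}(\pi(x))|)$. By Theorem \ref{ingram} the family
satisfies the height inequality. The fibers of $\pi$ have at most $C$
points for some $C$, so a class in $X'$ with $\delta(f)\leq D$ is the
image of a point of $U$ of degree at most $CD$. For large $D$ we have
$D^{-2-\eps}\leq(CD)^{-2-\eps/2}$, and we conclude by Theorem \ref{main}.
\end{proof}

\begin{coro}
\label{orbits}
Let $X$ be as above and let $0<\alpha<1/(N+1)$. There is $\kappa>0$ such
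that, in any set of $M$ non-Latt\`es PCF classes in $X$, the number of
classes with $\delta(f)\leq M^\alpha$ is $O(M^{1-\kappa})$.
\end{coro}

\begin{proof}
Apply Theorem \ref{pcf} with $D=M^\alpha$ and $\alpha(N+1+\eps)<1$.
\end{proof}

\subsection{The case of quadratic polynomials}

\begin{coro}
\label{gleason}
Let $P\in\Q[c]$ be squarefree of degree $M$, and suppose that $z^2+c$ is
PCF for every root $c$ of $P$. Let $0<\eps<1/2$. Then $P$ has
$O(M^{1/2+\eps})$ irreducible factors, and $O(M^{1-\eps})$ roots of degree
at most $M^{1/2-\eps}$. The constants depend only on $\eps$.
\end{coro}

This applies to the Gleason polynomials, and also to the polynomials that
define the Misiurewicz parameters of a given preperiod and period.

\begin{proof}
The maps $z^2+c$ are pairwise non-conjugate, are not Latt\`es maps, and
form a curve in $\mathrm{M}_2$. By Theorem \ref{pcf}, $P$ has
$O(D^{2+\eps})$ roots of degree at most $D$, which gives the second
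statement. It also shows that $P$ has $O(D^{1+\eps})$ factors of degree
between $D/2$ and $D$. Summing over dyadic ranges, there are
$O(M^{1/2+\eps})$ factors of degree at most $\sqrt M$. There are at most
$\sqrt M$ other factors.
\end{proof}

\section{Examples}
\label{examples}

\subsection{Lower bounds}

\begin{ex}
\label{torus}
Let $U=\A^N$ with $N\geq1$, let $f_x(z)=z^2$, and take the coordinates of
$x$ as marked points. Then $\hh(x)=\sum h(x_l)\geq h(x)$. A point of order
$n\leq D$ in $(\C^\times)^N$ has degree at most $D$ and satisfies
$\hh(x)=0$. There are at least $\varphi(n)n^{N-1}$ points of order $n$,
and the sum of these numbers for $n\leq D$ has order $D^{N+1}$. So the
exponent in Theorem \ref{main} is optimal for every $N$.
\end{ex}

\begin{ex}
\label{unicritical}
Let $f_c(z)=z^d+c$. The polynomial $f_c^n(0)$ in $c$ is monic of degree
$d^{n-1}$. Its derivative is $1$ modulo $d$, so its roots are simple, as
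Gleason observed. They are PCF parameters of degree at most $d^{n-1}$, and
at most $d-1$ of them give the same conjugacy class. Hence
$N_d(D)\geq D/d^2$.
\end{ex}

\subsection{The exponent for the moduli space}

Theorem \ref{A} and Example \ref{unicritical} give
$$1\leq\liminf_{D\to\infty}\frac{\log N_d(D)}{\log D}
\leq\limsup_{D\to\infty}\frac{\log N_d(D)}{\log D}\leq2d-1 .$$
We do not know the exact exponent. If the Gleason and Misiurewicz
polynomials are irreducible, then the exponent for the family $z^2+c$ is
$1$, whereas our bound is $2$. Example \ref{torus} shows that any
improvement has to use more about critical points than the height
inequality.

\end{document}
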